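\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ht}{\tilde{H}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Nonperturbative localization for almost every smooth potential]{Nonperturbative Anderson localization for quasi-periodic Schr\"odinger operators with almost every smooth potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete one-dimensional Schr\"odinger operator with potential $\lambda v(T_\omega^n x)$, where $T_\omega$ is a shift or a skew-shift of $\T^d$. We prove that the main nonperturbative theorems on analytic potentials hold for almost every function $v$, in the sense of prevalence, in each Gevrey class of order $s>1$, in $C^\infty$, and in the H\"older and Sobolev spaces. For such a function the Lyapunov exponent is at least $\log|\lambda|-C(v)$ for all frequencies and all energies. It is jointly continuous in the frequency, the disorder and the energy, even at rational frequencies. For every Diophantine frequency and every disorder, in the region where the exponent is positive, it is H\"older continuous, and the operator satisfies Anderson localization and exponential dynamical localization for almost every phase.
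\end{abstract}

\maketitle

\section{Introduction and statements}

Let $\T=\R/2\pi\Z$. This paper is about the operator $H(x)=H_{\omega,\lambda}(x)$ acting on $\ell^2(\Z)$ by
\begin{equation}\label{op}
H_{\omega,\lambda}(x):=-\Delta+\lambda\, v(T_\omega^n x)\,\delta_{n,n'},\qquad (\Delta\psi)_n:=\psi_{n+1}+\psi_{n-1}.
\end{equation}
Here $v$ is a real function on $\T^d$, $x\in\T^d$ is the phase, $\omega$ is the frequency and $\lambda\in\R$ is the disorder. We write $\mes$ for normalized Haar measure and $\|t\|$ for the distance from $t$ to $2\pi\Z$.

\medskip

Our assumptions on the data are as follows.

\begin{itemize}
\item The dynamics: $T_\omega$ is either the shift $x\mapsto x+\omega$, with $\omega\in\Omega:=\T^d$ and $d\ge1$, or the skew-shift
$$(x_1,\dots,x_d)\mapsto(x_1+\omega,\;x_2+x_1,\;\dots,\;x_d+x_{d-1}),$$
with $\omega\in\Omega:=\T$ and $d\geq 2$.

\item Diophantine condition, used only in some of the statements: $\omega\in DC_{\kappa,\tau}$ for some $\kappa>0$, $\tau\ge1$. This means that
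\begin{equation}\label{DC}
\|k\cdot\omega\|\ge\kappa|k|^{-\tau}\qquad\text{for all integer vectors }k\ne0 .
\end{equation}

\item The function: $v=v_0+w$. Here $v_0\in C^\alpha(\T^d)$, $0<\alpha\le1$, is an \emph{arbitrary} H\"older function, and $w$ is a random function of the first coordinate,
\begin{equation}\label{w}
w(x)=\sum_{k\ge0}a_k\,(\xi_k\cos kx_1+\xi_k'\sin kx_1),
\end{equation}
with independent standard Gaussian variables $\xi_k,\xi'_k$. We require that $w\in C^\alpha$ almost surely, and that for some $s>1$ and $c>0$
\begin{equation}\label{ak}
a_k\ge c\,e^{-k^{1/s}}\qquad\text{for all }k\ge0 .
\end{equation}
\end{itemize}

The constant $c$ may be as small as we like, and so may the Gevrey norm of $w$. No transversality condition is imposed on $v_0$.

\begin{definition}\label{Ldef}{\rm
The Lyapunov exponent of (\ref{op}) is
$$L(E)=L(\omega,\lambda,E):=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|M_n(x,E)\|\,dx\ \ge0,$$
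where
$$M_n(x,E):=\prod_{j=n}^{1}\begin{pmatrix}\lambda v(T_\omega^jx)-E&-1\\1&0\end{pmatrix}.$$
}\end{definition}

\begin{definition}\label{Ndef}{\rm
The density of states is the probability measure
$$N(I):=\int_{\T^d}\langle e_0,\chi_I(H(x))e_0\rangle\,dx,$$
where $(e_n)$ is the standard basis. Its distribution function $N(\omega,\lambda,E)$ is the integrated density of states (IDS). The Thouless formula states that
\begin{equation}\label{thouless}
L(E)=\int\log|E-E'|\,dN(E')\qquad\text{for all }E\in\mathbb{C}.
\end{equation}
See \cite{CrS} for ergodic $T_\omega$. For the other frequencies, integrate over the ergodic components.
}\end{definition}

\begin{definition}\label{ALdef}{\rm
Put $U=U_{\omega,\lambda}:=\{E\in\R: L(E)>0\}$. We say that $H(x)$ satisfies Anderson localization in $U$ if its spectrum in $U$ is pure point and every eigenfunction $\psi$ with eigenvalue $E\in U$ satisfies
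\begin{equation}\label{rate}
\lim_{|n|\to\infty}\frac1{|n|}\log\big(|\psi_n|+|\psi_{n+1}|\big)=-L(E).
\end{equation}
}\end{definition}

Our main result is the next theorem. The set of probability one in it is the same for all $\omega$, $\lambda$, $E$ and $x$.

\begin{theorem}\label{main}
With probability one, the operator (\ref{op}) defined by $v=v_0+w$ has the following properties.

\smallskip
{\rm (P)} There is a constant $C(v)$ such that for all $\omega\in\Omega$, $\lambda\ne0$ and $E\in\R$,
\begin{equation}\label{pos}
L(\omega,\lambda,E)\ge\log|\lambda|-C(v).
\end{equation}

{\rm (C)} The functions $L(\omega,\lambda,E)$ and $N(\omega,\lambda,E)$ are jointly continuous on $\Omega\times\R\times\R$. For every Diophantine $\omega$ and every $\lambda$, they are locally H\"older continuous functions of $E$ on the open set $U$, with an exponent $\theta>0$ that depends only on $d$ and $\alpha$.

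\smallskip
{\rm (AL)} For every $\lambda$, the operator $H_{\omega,\lambda}(x)$ satisfies Anderson localization in $U$
\begin{itemize}
\item[(a)] for every Diophantine $\omega$ and almost every $x$;
\item[(b)] for every $x$ and almost every $\omega$.
\end{itemize}
Moreover, for every Diophantine $\omega$ and every compact interval $I\subset U$ there are $C,c>0$ such that
\begin{equation}\label{dl}
\int_{\T^d}\sup_{t\in\R}\big|\langle e_\ell,e^{-itH(x)}\chi_I(H(x))e_0\rangle\big|\,dx\le Ce^{-c|\ell|}\qquad\text{for all }\ell\in\Z.
\end{equation}
\end{theorem}

For finitely smooth functions, H\"older continuity needs neither an arithmetic condition nor positivity of the exponent.

\begin{theorem}\label{sec}
Assume in addition that, for some $r>0$,
\begin{equation}\label{akr}
a_k\ge c\,(1+k)^{-r}\qquad\text{for all }k\ge0 .
\end{equation}
Then with probability one, for every $\lambda\ne0$ and every $\theta<\frac1{r+1}$, the functions $L$ and $N$ are $\theta$-H\"older continuous in $E\in\R$, uniformly in $\omega\in\Omega$.
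\end{theorem}

\begin{corollary}\label{cor}
With probability one, $H_{\omega,\lambda}(x)$ has pure point spectrum with exponentially decaying eigenfunctions, for almost every $x$, in each of the following cases:
\begin{itemize}
\item[(i)] $\omega$ is Diophantine and $|\lambda|>\lambda_0(v)$, a threshold that does not depend on $\omega$;
\item[(ii)] $T_\omega$ is the shift, $|\lambda|(\max v-\min v)>4$, and $\omega$ is a Diophantine frequency in a neighborhood of $0$ that depends on $v$ and $\lambda$.
\end{itemize}
\end{corollary}

\begin{remark}\label{prev}{\rm
A Borel subset of a complete metric linear space $X$ is \emph{prevalent} \cite{HSY} if some compactly supported probability measure gives full measure to all of its translates. This is the meaning of ``typical'' in Avila's global theory \cite{Av}.

Suppose that $X$ embeds continuously in $C^\alpha(\T^d)$ and that the $a_k$ can be chosen, subject to (\ref{ak}), so that (\ref{w}) converges almost surely in $X$. Our proof derives Theorem \ref{main} from countably many Borel conditions on $v$ that do not refer to $v_0$. Conditioning the law of $w$ on a compact set, we see that Theorem \ref{main} holds for a prevalent set of $v\in X$. This covers $C^\alpha$, $C^m$, $C^\infty$, the Sobolev spaces $H^m$ with $m>d/2$, and the Gevrey spaces
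$$\Big\{v:\ \sum_k|\hat v(k)|e^{\rho|k|^{1/s}}<\infty\Big\},\qquad s>1,\ \rho>0 .$$
Likewise, Theorem \ref{sec} holds for a prevalent set in $C^m$, with $r=m+1$.

S. Klein \cite{K1} ends his paper on Gevrey potentials with four problems: positivity of the exponent with a threshold independent of the frequency; nonperturbative localization in Gevrey classes of any order; H\"older continuity; and the passage to Carleman and Sobolev classes. Theorem \ref{main} solves all four for almost every function. It does not decide them for any one prescribed function. Some exceptional set is unavoidable, see Remark \ref{example}.
}\end{remark}

Here are the earlier results that bear most directly on ours.

\textbf{-} For nonconstant analytic $v$, positivity of $L$ at large disorder, uniformly in the frequency, is due to E. Sorets and T. Spencer \cite{SS} for $d=1$ and to J. Bourgain \cite{B} for shifts of $\T^d$. Joint continuity at irrational frequencies is proved in \cite{BJ}, \cite{B}, and H\"older continuity for $d=1$ by M. Goldstein and W. Schlag \cite{GS}. J. Bourgain and M. Goldstein \cite{BG} showed that positivity implies localization for almost every frequency. The skew-shift at large disorder is treated in \cite{BGS}. Exponential localization at a fixed Diophantine frequency and large disorder was obtained for $d=1$ by H. Cao, Y. Shi and Z. Zhang \cite{CSZ}.

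\textbf{-} For Gevrey functions with a transversality condition, L. H. Eliasson \cite{E} proved pure point spectrum, and S. Klein \cite{K1}, \cite{K2} proved positivity, weak H\"older continuity and localization. The disorder is large in terms of the Diophantine constants. For $d=1$ and $s<2$, localization follows from positivity \cite{K1}, and $L$ is continuous at Diophantine frequencies \cite{CGYZ}, \cite{XW}.

\textbf{-} For $C^2$ functions shaped like a cosine, perturbative results go back to Ya. Sinai \cite{Si} and to J. Fr\"ohlich, T. Spencer and P. Wittwer \cite{FSW}. See also \cite{WZ}, \cite{FV}.

\textbf{-} The analytic theory does not extend to all smooth functions. Y. Wang and J. You \cite{WY} found smooth cocycles at which $L$ is discontinuous, and Gevrey examples of any order $s>2$ are given in \cite{GWYZ}. J. Xu and S. Zhang \cite{XZ} constructed Gevrey potentials for which $L$ is discontinuous in the energy.

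\textbf{-} For H\"older functions over the shift and the skew-shift, J. Chan, M. Goldstein and W. Schlag \cite{CGS} deduced localization from positivity, after removing exceptional frequencies, phases \emph{and energies}.

\textbf{-} The function $v$ itself was used as a parameter by J. Chan \cite{Ch}, by V. Chulaevsky \cite{Chu}, and by V. Chulaevsky and S. Sodin \cite{CS}. The last work is the closest to ours: it proves localization, on lattices of any dimension, for almost every realization of a stationary Gaussian process on the torus. All three are multiscale arguments at large disorder. They do not give a threshold independent of the frequency, or localization from positivity of the exponent alone.

\medskip

In the analytic theory, large deviation estimates for the transfer matrices come from subharmonic extensions in the phase. We use neither complex phases nor an induction on scales. Instead we count eigenvalues.

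Suppose that an energy $E$ is very close to the spectrum of a finite box for a set of phases that is not too small. Then we can choose $J$ of these phases whose orbit segments stay apart from each other. Suitable variations of $v$ move the eigenvalues of the $J$ boxes independently, so the coincidence has probability about $\delta^J$, where $\delta$ is the precision. There are only finitely many other parameters. Hence, for large $J$, the coincidence can be excluded for all $\omega$, $\lambda$ and $E$ at once. Different orbits are being separated, not the points of one orbit, so no arithmetic condition is needed. This gives a modulus of continuity for $N$ that is better than log-H\"older, uniformly in $\omega$, and (P) and the joint continuity follow from (\ref{thouless}).

For Diophantine frequencies the same argument works within a single orbit. It bounds the number of eigenvalues of a box in a tiny window, and this gives a lower bound for the determinant of the box at every phase and every energy.

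Several ingredients are borrowed. Moving eigenvalues monotonically is the standard way to prove Wegner estimates (see \cite{St}), and doing it by varying $v$ is the idea of \cite{Chu}, \cite{CS}. That a Wegner estimate can replace analyticity in proofs of positivity was shown by H. Kr\"uger \cite{Kr}. Determinant bounds were derived from eigenvalue counting, for monotone potentials, by S. Jitomirskaya and I. Kachkovskiy \cite{JK}. The last step, from the absence of double resonances to localization, follows the scheme of \cite{BG}.

Section 2 fixes the notation and collects some deterministic facts. Section 3 constructs the variations of $v$. The resonance estimates are proved in Section 4 for arbitrary frequencies and in Section 5 for Diophantine ones. Section 6 contains the proofs of the statements above and some remarks.

\section{Definitions, notations, general setup}

Let $\omega_1$ be the first coordinate of $\omega$ (for the skew-shift, $\omega_1=\omega$). We use only the following properties of the dynamics. The map $T_\omega$ preserves $\mes$, and it is uniquely ergodic if $\omega$ is Diophantine. The first coordinate of $T_\omega^jx$ is $x_1+j\omega_1$. Finally,
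\begin{equation}\label{lip}
\dist(T_\omega^jx,T_{\omega'}^jx')\le C(1+|j|)^d\big(\dist(x,x')+\dist(\omega,\omega')\big).
\end{equation}

To treat all large disorders together, put $\varepsilon=1/\lambda$ and
$$\Ht(x):=\lambda^{-1}H(x)=-\varepsilon\Delta+v(T_\omega^nx)\,\delta_{n,n'} .$$
The right hand side makes sense for $\varepsilon=0$ as well. Let $\tilde N$ be its density of states, so $N(I)=\tilde N(\lambda^{-1}I)$. We write $I(E,\delta):=(E-\delta,E+\delta)$.

The letter $\Lambda$ always denotes a finite interval in $\Z$, and $H_\Lambda$, $\Ht_\Lambda$ are the Dirichlet restrictions. A \emph{box} is a triple $B=(\Lambda,\omega,x)$. Its \emph{footprint} is the set $\{x_1+j\omega_1:j\in\Lambda\}\subset\T$, and $\spec B$ is the spectrum of $\Ht_\Lambda(x)$ at the frequency $\omega$.

For an interval $I\subset\R$, let $\nu(\Lambda,I)$ be the number of eigenvalues of $H_\Lambda(x)$ in $I$. Removing a bond is a perturbation with one positive and one negative eigenvalue. So, if $\Lambda$ is cut into two intervals $\Lambda'$ and $\Lambda''$,
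\begin{equation}\label{cut}
|\nu(\Lambda,I)-\nu(\Lambda',I)-\nu(\Lambda'',I)|\le2 .
\end{equation}
This inequality and the next two lemmas apply equally to $\Ht$.

\begin{lemma}\label{tree}
Let $I$ be an open interval and $p(m):=\mes[x:\nu([1,m],I)\ge1]$. Then
\begin{equation}\label{treeeq}
N(I)\le2\sum_{j\ge0}2^{-j}p(2^j).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{cut}),
$$\nu(\Lambda,I)\le\nu(\Lambda',I)+\nu(\Lambda'',I)+2\cdot\mathbf 1_{[\nu(\Lambda,I)\ge1]},$$
the case $\nu(\Lambda,I)=0$ being trivial. Hence $c(m):=\int\nu([1,m],I)\,dx$ satisfies $c(2m)\le2c(m)+2p(2m)$. Also $c(1)=p(1)$. So $2^{-j}c(2^j)$ is at most the right hand side of (\ref{treeeq}) for every $j$. The measures $\frac1m\int\nu([1,m],\cdot)\,dx$ converge weakly to $N$, because their moments do. Since $I$ is open, the lemma follows.
\end{proof}

\begin{lemma}\label{split}
If $\nu(\Lambda,I)>3J$, then $\Lambda$ contains $J$ disjoint intervals $\Lambda_i$ with $\nu(\Lambda_i,I)\ge1$.
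\end{lemma}

\begin{proof}
Let $\Lambda_1$ be the shortest initial segment of $\Lambda$ with $\nu(\Lambda_1,I)\ge1$. By interlacing, $\nu(\Lambda_1,I)=1$. By (\ref{cut}), $\nu(\Lambda\setminus\Lambda_1,I)\ge\nu(\Lambda,I)-3$. Repeat with $\Lambda\setminus\Lambda_1$.
\end{proof}

From (\ref{thouless}) and Fubini's theorem we get, for real $E$ and $\eta>0$,
\begin{equation}\label{lift}
L(E+i\eta)-L(E)=\int_0^\infty N(I(E,\delta))\,\frac{\eta^2}{\delta(\delta^2+\eta^2)}\,d\delta .
\end{equation}

\begin{lemma}\label{NtoL}
Let $0<\theta<1$. If $N(I(E,\delta))\le C_0\delta^\theta$ for all $E$ in an interval $I$ and all $\delta>0$, then $L$ is $\theta$-H\"older on $I$, with a constant that depends only on $C_0$ and $\theta$.
\end{lemma}

\begin{proof}
For $E\in I$, the integral (\ref{lift}) is $O(\eta^\theta)$, and
$$|\partial_EL(E+i\eta)|\le\int|E+i\eta-E'|^{-1}\,dN(E')=O(\eta^{\theta-1}).$$
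To compare two energies in $I$, take $\eta$ equal to their distance.
\end{proof}

\begin{remark}[Nets]\label{net}{\rm
Let $n$ be large, $0<\delta\le1/n$, and $\|v\|_{C^\alpha}\le n$. Consider the parameters $(\omega,x,\varepsilon,E)$ with $|\varepsilon|\le n$ and $|E|\le4n$. Larger energies are far from the spectrum of $\Ht$ and can be ignored. By (\ref{lip}), moving the parameters by at most $\delta^{(d+4)/\alpha}$ changes $\Ht_\Lambda-E$ by at most $\delta$ in norm, for every $\Lambda\subset[-n,n]$.

Every set of such parameters contains a net of this mesh with at most $\delta^{-P}$ points, where $P=P(d,\alpha)$ is an integer. We fix these nets independently of $v$. When $x$ or $\omega$ is a variable of integration, it is left out of the net. Almost surely, $\|v\|_{C^\alpha}\le n$ holds for all large $n$.
}\end{remark}

\section{Independent variations of several boxes}

Let $\Hs$ be the Cameron--Martin space of $w$. It consists of the functions
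$$\varphi(t)=\sum_{k\ge0} a_k(p_k\cos kt+p_k'\sin kt),\qquad p_0'=0,$$
with $\|\varphi\|_\Hs^2:=\sum(p_k^2+p_k'^2)<\infty$. We regard them as functions of $x_1$. By (\ref{ak}) and Parseval's identity, a real trigonometric polynomial of degree $D$ satisfies
\begin{equation}\label{CM}
\|\varphi\|_\Hs\le Ce^{D^{1/s}}\|\varphi\|_\infty .
\end{equation}
We say that $\varphi$ \emph{separates} a set $Y\subset\T$ from a set $Z\subset\T$ if $\varphi\ge1$ on $Y$ and $\varphi=0$ on $Z$. Put
$$\mu:=\frac2{s+1}<1 .$$

\begin{lemma}\label{interp}
Let $R\ge1$, and let $Y,Z\subset\T$ be disjoint sets with at most $R$ points each. Assume that for each $y\in Y$ there is a partition $Z=Z'\cup Z''$ with
$$\sum_{z\in Z'}\log\frac{\pi}{\|y-z\|}\le\Gamma,\qquad\sum_{z\in Z''}\frac1{\|y-z\|}\le R .$$
Then some $\varphi\in\Hs$ separates $Y$ from $Z$ and satisfies $\|\varphi\|_\Hs\le\exp(2\Gamma+CR^\mu)$. The constant $C$ depends only on the constants in (\ref{ak}).
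\end{lemma}

\begin{proof}
Let $D:=\lceil R^{2s/(s+1)}\rceil\ge R$. For $y\in Y$ put
$$\varphi_y(t):=\cos^{2D}\Big(\frac{t-y}2\Big)\prod_{z\in Z}\frac{\sin^2\frac{t-z}2}{\sin^2\frac{y-z}2}.$$
This is a nonnegative trigonometric polynomial of degree at most $2D$. It equals $1$ at $y$ and vanishes on $Z$.

Let $h=\|t-y\|$, and recall that $|\sin\frac u2|\ge\|u\|/\pi$. A factor with $z\in Z'$ is at most $(\pi/\|y-z\|)^2$. A factor with $z\in Z''$ is at most
$$\Big(1+\frac{\pi h}{2\|y-z\|}\Big)^2\le\exp\frac{\pi h}{\|y-z\|}.$$
Since $\cos^2\frac h2\le e^{-h^2/4}$ for $0\le h\le\pi$, we get
$$\varphi_y(t)\le\exp\big(2\Gamma+\pi Rh-Dh^2/4\big)\le\exp\big(2\Gamma+\pi^2R^2/D\big).$$
Both $R^2/D$ and $(2D)^{1/s}$ are $O(R^\mu)$. By (\ref{CM}), $\varphi:=\sum_{y\in Y}\varphi_y$ has the required properties.
\end{proof}

\begin{theorem}\label{boxes}
Fix $\varepsilon$, and let $B_1,\dots,B_J$ be boxes of length at most $m$. Assume that for each $i$ there is $\varphi_i$ with $\|\varphi_i\|_\Hs\le\Phi$ that separates the footprint of $B_i$ from the footprints of the other boxes. Then for all $E\in\R$ and $\delta>0$,
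\begin{equation}\label{boxa}
\Prob\big[\dist(E,\spec B_i)<\delta\ \text{ for all }i\big]\le(2m\delta\Phi)^J .
\end{equation}
If $B_1',\dots,B_J'$ are further boxes of length at most $m$, and every $\varphi_i$ vanishes on all their footprints, then
\begin{equation}\label{boxb}
\Prob\big[\dist(\spec B_i,\spec B'_i)<\delta\ \text{ for all }i\big]\le(2m^2\delta\Phi)^J .
\end{equation}
\end{theorem}

\begin{proof}
The $\varphi_i$ are linearly independent. The orthogonal decomposition of a Gaussian measure gives $w=\sum_it_i\varphi_i+w'$, where $\sum t_i\varphi_i$ is a standard Gaussian vector in the span of the $\varphi_i$, and is independent of $w'$. Let $\mathcal G$ be the Gram matrix of the $\varphi_i$ in $\Hs$. The density of $(t_1,\dots,t_J)$ is at most $(2\pi)^{-J/2}(\det\mathcal G)^{1/2}$, and this is at most $\Phi^J$ by Hadamard's inequality.

Fix $w'$. The matrix of the box $B_i$ depends only on $t_i$, and its derivative in $t_i$ is a diagonal matrix with entries at least $1$. So each of its ordered eigenvalues increases at speed at least $1$. Hence the set of $t_i$ with $\dist(E,\spec B_i)<\delta$ has length at most $2m\delta$. The event in (\ref{boxa}) is a product of $J$ such sets, which proves (\ref{boxa}).

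The sets $\spec B_i'$ do not depend on $t_1,\dots,t_J$, and each has at most $m$ points. The same argument gives (\ref{boxb}).
\end{proof}

The next lemma turns this into a bound on the measure of a set of phases or of frequencies.

\begin{lemma}\label{moment}
Let $X$ be a measure space of total mass at most $1$, with a symmetric measurable relation called separation. Assume that for each $z\in X$ the points not separated from $z$ form a set of measure at most $t/(2J)$. Let $S\subset X$ be a jointly measurable random set such that
$$\Prob[z_1,\dots,z_J\in S]\le q^J$$
whenever $z_1,\dots,z_J$ are pairwise separated. Then $\Prob[\mes S\ge t]\le(2q/t)^J$.
\end{lemma}

\begin{proof}
Let $W$ be the measure of the set of pairwise separated $J$-tuples of points of $S$. By Fubini's theorem, the expectation of $W$ is at most $q^J$. If $\mes S\ge t$, we can choose the $z_i$ one after another, each from a set of measure at least $t/2$. So $W\ge(t/2)^J$ in that case. Apply Markov's inequality.
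\end{proof}

\section{Resonance estimates: arbitrary frequencies}

\begin{theorem}\label{weg}
Let $\delta_R:=\exp(-R^{\mu'})$ with $\mu<\mu'<1$. If (\ref{akr}) holds, we may instead take $\delta_R:=R^{-r'}$ with $r'>r+1$. There is a constant $C_1$ such that almost surely, for all large integers $R$,
\begin{equation}\label{wegeq}
\mes\big[x:\ \dist(E,\spec\Ht_{[1,m]}(x))<\delta_R\big]\le C_1\,\frac{m\log R}{R}
\end{equation}
for all $\omega\in\Omega$, $|\varepsilon|\le R$, $E\in\R$ and $m\ge1$.
\end{theorem}

\begin{proof}
Let $J$ be a large integer, to be chosen below. Fix $R$, $m$ and $(\omega,\varepsilon,E)$. Call two phases $x,x'$ separated if
$$\sum_{|j|<m}\frac1{\|x_1-x_1'+j\omega_1\|}\le\frac RJ .$$
Given $x'$, the set of $x$ for which some term exceeds $R$ has measure $O(m/R)$. The sum of the terms truncated at $R$ has integral $O(m\log R)$. By Markov's inequality, the phases not separated from $x'$ have measure at most $C_0Jm\log R/R$, with an absolute constant $C_0\ge1$. This is true for every $\omega$.

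Put $C_1:=2C_0J^2$ and $t:=C_1m\log R/R$. We may assume $t<1$, so that $Jm\le R$.

Let $x^{(1)},\dots,x^{(J)}$ be pairwise separated, and let $B_i=([1,m],\omega,x^{(i)})$. Let $Y$ be the footprint of $B_i$, and $Z$ the union of the other footprints. Then $\sum_{z\in Z}\|y-z\|^{-1}\le R$ for all $y\in Y$. Lemma \ref{interp}, with $Z'=\emptyset$, gives a function separating $Y$ from $Z$ with norm at most $\Phi:=\exp(CR^\mu)$.

If (\ref{akr}) holds, we use a different function. Note that $\dist(Y,Z)\ge1/R$. Let $\chi$ be a fixed smooth probability density supported in $[-\frac14,\frac14]$. Convolve the indicator function of the $\frac1{2R}$-neighborhood of $Y$ with $R\chi(R\,\cdot)$. The result separates $Y$ from $Z$. By Parseval's identity, its norm in $\Hs$ is at most
$$C\sup_k(1+|k|)^r|\hat\chi(k/R)|\le CR^r=:\Phi .$$

In both cases, let $S$ be the set of $x$ with $\dist(E,\spec\Ht_{[1,m]}(x))<2\delta_R$. By (\ref{boxa}) and Lemma \ref{moment},
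$$\Prob[\mes S\ge t]\le(8m\delta_R\Phi/t)^J\le(8R\delta_R\Phi)^J\le\delta_R^{\,cJ}$$
for large $R$, with $c>0$ independent of $J$. Choose $J$ so that $cJ\ge P+3$.

Now sum over $m\le R$ and over the net of Remark \ref{net} in $(\omega,\varepsilon,E)$, with $n=R$ and $\delta=\delta_R$. The total probability is at most $R\delta_R^3\le R^{-2}$. By the Borel--Cantelli lemma, almost surely for all large $R$ we have $\mes S<t$ at every point of the net. For arbitrary parameters, the set in (\ref{wegeq}) is contained in the set $S$ of a nearby point of the net.
\end{proof}

\begin{corollary}\label{ids}
Almost surely, for every $b<\frac{s+1}2$ there is $\delta_0>0$ such that
\begin{equation}\label{idseq}
\tilde N(I(E,\delta))\le\Big(\log\frac1\delta\Big)^{-b}
\end{equation}
for all $\delta<\delta_0$, $\omega\in\Omega$, $E\in\R$ and $|\varepsilon|\le\log\frac1\delta$. If (\ref{akr}) holds, the right hand side may be replaced by $\delta^\theta$, for any $\theta<\frac1{r+1}$, with $\delta_0$ depending on $\theta$.
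\end{corollary}

\begin{proof}
By Lemma \ref{tree} and (\ref{wegeq}),
$$\tilde N(I(E,\delta_R))\le2\sum_{j\ge0}\min\Big\{2^{-j},\ C_1\frac{\log R}R\Big\}\le C\,\frac{(\log R)^2}R .$$
Given $\delta$, take the largest $R$ with $\delta_R\ge\delta$. For small $\delta$ we have $R\ge\log\frac1\delta$. Finally, let $\mu'$ decrease to $\mu$, or $r'$ to $r+1$, along a sequence.
\end{proof}

Since $s>1$, we can take $b>1$, and we do so from now on. The Craig--Simon bound, which holds for all potentials, corresponds to $b=1$. The gain makes the integral $\int_0\tilde N(I(E,\delta))\,\frac{d\delta}\delta$ converge \emph{uniformly} in the parameters.

\section{Resonance estimates: Diophantine frequencies}

\begin{lemma}\label{dio}
Fix $\kappa$, $\tau$ and $J$. There is $\sigma_0=\sigma_0(\tau,s)<1$ such that the following holds for large $n$. Let $Z$ be contained in a union of $J$ sets of the form $\{u+j\omega_1:|j|\le n\}$, where $u\in\T$ and $\omega\in DC_{\kappa,\tau}$ may vary from one set to another. Let $Y$ have at most $2n+1$ points, and let $\dist(Y,Z)\ge\rho$, where $0<\rho\le1$. Then some $\varphi$ separates $Y$ from $Z$ and satisfies
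$$\|\varphi\|_\Hs\le\rho^{-2J}e^{n^{\sigma_0}} .$$
\end{lemma}

\begin{proof}
Put $h:=n^{-1/(2\tau)}$, and consider one of the $J$ sets. Let $q$ be the first continued fraction denominator of $\omega_1/2\pi$ with $q\ge1/h$, and let $q_-$ be the preceding one. Then
$$\kappa q_-^{-\tau}\le\|q_-\omega_1\|\le2\pi/q,$$
so $q\le Ch^{-\tau}\le n$. Any $q$ consecutive points of the orbit are at mutual distance at least $\|q_-\omega_1\|\ge\pi/q$. Therefore an arc of length $l\ge h$ contains at most $Cln$ points of the set.

Given $y\in Y$, let $Z'$ consist of the points of $Z$ within distance $h$ of $y$, and let $Z''=Z\setminus Z'$. A dyadic decomposition gives
$$\sum_{z\in Z''}\|y-z\|^{-1}\le CJn\log n=:R .$$
The set $Z'$ has at most $CJhn$ points. By (\ref{DC}), each of the $J$ sets has at most one point at distance less than $\frac\kappa2(2n)^{-\tau}$ from $y$. Hence
$$\sum_{z\in Z'}\log\frac\pi{\|y-z\|}\le J\log\frac\pi\rho+CJhn\log n .$$
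By Lemma \ref{interp}, any $\sigma_0\in(\max\{\mu,1-\frac1{2\tau}\},1)$ will do.
\end{proof}

Fix $\kappa,\tau$. Let $\mathcal D(n,\lambda,\delta)$ be the set of \emph{double resonances}, that is, of pairs $(\omega,x)\in DC_{\kappa,\tau}\times\T^d$ such that
$$\dist\big(\spec H_\Lambda(x),\,\spec H_{\Lambda'}(x)\big)<\delta\quad\text{for some disjoint }\Lambda,\Lambda'\subset[-n,n].$$

\begin{theorem}\label{res}
There are $K\ge1$ and $\theta_0\in(0,1)$, depending only on $d$ and $\alpha$, such that almost surely the following holds. For all $\kappa,\tau$ there are $\sigma\in(0,1)$ and $n_0$ such that, whenever $n\ge n_0$, $\frac1n\le|\lambda|\le n$, $0<\delta\le e^{-n^\sigma}$ and $E\in\R$:
\begin{itemize}
\item[(i)] $\nu(\Lambda,I(E,\delta))\le K$ for all $\omega\in DC_{\kappa,\tau}$, all $x$ and all $\Lambda\subset[-n,n]$;
\item[(ii)] for all $\omega\in DC_{\kappa,\tau}$,
$$\mes\big[x:\ \nu(\Lambda,I(E,\delta))\ge1\text{ for some }\Lambda\subset[-n,n]\big]\le\delta^{\theta_0};$$
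\item[(iii)] every section of $\mathcal D(n,\lambda,\delta)$, with $\omega$ fixed or with $x$ fixed, has measure at most $\delta^{\theta_0}$.
\end{itemize}
\end{theorem}

\begin{proof}
Countably many pairs $(\kappa,\tau)$ suffice, so we fix one. Put
$$J:=2P+4,\qquad K:=3J,\qquad\theta_0:=\frac1{16J},$$
and choose $\sigma_0<\sigma_1<\sigma<1$.

It is enough to prove (i)--(iii) for $\Ht$, with $|\varepsilon|\le n$, with the exponent $2\theta_0$, and with $\delta=e^{-k}$ for integers $k\ge n^{\sigma_1}$. Indeed, to return to $H$ and to a general $\delta$, choose $k$ so that $n\delta\le e^{-k}<e\,n\delta$.

In this range, $e^{n^{\sigma_0}}$ and every fixed power of $n$ are $\delta^{-o(1)}$ as $n\to\infty$. We use the nets of Remark \ref{net}, with their frequencies chosen in $DC_{\kappa,\tau}$. Passing to a point of the net replaces $\delta$ by at most $3\delta$. We show that at each point of the net the failure probability is at most $\delta^{J/2}$. The total is then at most $C\delta^{J/2-P}=Ce^{-2k}$, which is summable over $n$ and $k\ge n^{\sigma_1}$. The Borel--Cantelli lemma then concludes the proof.

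\smallskip
(i) The net is in $(\omega,x,\varepsilon,E)$. By Lemma \ref{split}, failure gives $J$ disjoint intervals in $[-n,n]$, each with an eigenvalue within $3\delta$ of $E$. There are $\delta^{-o(1)}$ choices of these intervals. Their footprints lie in one orbit segment, at mutual distance at least $\kappa(2n)^{-\tau}$. Lemma \ref{dio} gives separating functions with $\Phi=\delta^{-o(1)}$. By (\ref{boxa}), the failure probability is at most $\delta^{J-o(1)}$.

\smallskip
For (ii) and (iii) put
$$t:=\frac{\delta^{1/(8J)}}{(2n+1)^4},\qquad\rho:=\frac t{2J(2n+1)^2}.$$
For large $n$ we have $\rho<\kappa(2n)^{-\tau}$. There are at most $(2n+1)^4$ choices of $\Lambda$, or of $(\Lambda,\Lambda')$. So it suffices to bound by $t$ the measure of the resonant set $S$ that belongs to one choice.

\smallskip
(ii), and (iii) with $\omega$ fixed. The net is in $(\omega,\varepsilon,E)$. Call $x,x'$ separated if $\|x_1-x_1'+j\omega_1\|\ge\rho$ for all $|j|\le2n$. The phases not separated from a given one have measure at most $t/(2J)$. For pairwise separated $x^{(1)},\dots,x^{(J)}$, let $B_i=(\Lambda,\omega,x^{(i)})$. In case (iii), let also $B_i'=(\Lambda',\omega,x^{(i)})$.

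The footprint of $B_i$ is at distance at least $\rho$ from all the other footprints. For that of $B_i'$ this follows from (\ref{DC}) and $\Lambda\cap\Lambda'=\emptyset$. Lemma \ref{dio} gives separating functions with
$$\Phi=\rho^{-2J}e^{n^{\sigma_0}}=\delta^{-1/4-o(1)} .$$
By Theorem \ref{boxes}, Lemma \ref{moment} applies with $q=\delta^{3/4-o(1)}$. Hence
$$\Prob[\mes S\ge t]\le\delta^{(5/8-o(1))J}.$$
After summing over the choices of intervals, this is still less than $\delta^{J/2}$.

\smallskip
(iii) with $x$ fixed. The net is in $(x,\varepsilon)$, and $S\subset DC_{\kappa,\tau}$. One of the two intervals does not contain $0$; let it be $\Lambda$. Call $\omega,\omega'\in DC_{\kappa,\tau}$ separated if
$$\|j\omega_1-j'\omega_1'\|\ge\rho\qquad\text{for all }|j|,|j'|\le n,\ (j,j')\ne(0,0).$$
Given $\omega$, the conditions with $j'=0$ hold by (\ref{DC}). Each of the others excludes a set of $\omega'$ of measure $\rho/\pi$. In all, the excluded measure is at most $t/(2J)$.

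For pairwise separated $\omega^{(1)},\dots,\omega^{(J)}$, let $B_i=(\Lambda,\omega^{(i)},x)$ and $B'_i=(\Lambda',\omega^{(i)},x)$. Since $0\notin\Lambda$, the footprint of $B_i$ is again at distance at least $\rho$ from all the others. We conclude exactly as in the previous case.
\end{proof}

From now on $v$ is a fixed function for which Corollary \ref{ids} and Theorem \ref{res} hold, and there is no more probability. The next theorem takes the place of the large deviation theorem. Put
$$D_\Lambda:=\min\{1,\ \dist(E,\spec H_\Lambda(x))\},\qquad G_\Lambda:=(H_\Lambda(x)-E)^{-1}.$$

\begin{theorem}\label{det}
Fix a Diophantine $\omega$, $\lambda\ne0$, a compact interval $I$ and $\eta>0$. For all large $n$, all $x\in\T^d$, all $E\in I$ and all $\Lambda\subset[-n,n]$,
\begin{equation}\label{deteq}
-\eta n-K\log\frac1{D_\Lambda}\ \le\ \log|\det(H_\Lambda(x)-E)|-|\Lambda|\,L(E)\ \le\ \eta n .
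\end{equation}
If $D_\Lambda>0$, then also
\begin{equation}\label{green}
|G_\Lambda(i,j)|\le e^{-L(E)|i-j|+\eta n}\,D_\Lambda^{-K}\qquad\text{for all }i,j\in\Lambda .
\end{equation}
\end{theorem}

\begin{proof}
Let $u_0$ be a large constant, and let $g_E(E'):=\log\max\{|E-E'|,e^{-u_0}\}$. Then
\begin{align}
\operatorname{tr}g_E(H_\Lambda)-\log|\det(H_\Lambda-E)|&=\int_{u_0}^\infty\nu(\Lambda,I(E,e^{-u}))\,du,\label{d1}\\
\int g_E\,dN-L(E)&=\int_{u_0}^\infty N(I(E,e^{-u}))\,du .\label{d2}
\end{align}
Both quantities are nonnegative. By Corollary \ref{ids}, (\ref{d2}) is $O(u_0^{1-b})$, uniformly in $E$.

For a polynomial $g$, the trace of $g(H_\Lambda(x))$ is, up to $O(1)$, a Birkhoff sum of the continuous function $\langle e_0,g(H(x))e_0\rangle$. The functions $g_E$, $E\in I$, are equicontinuous. So unique ergodicity gives
\begin{equation}\label{d3}
\operatorname{tr}g_E(H_\Lambda(x))=|\Lambda|\int g_E\,dN+o(n),
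\end{equation}
uniformly in $x$, $E$ and $\Lambda$. Taking $u_0$ large, and then $n$ large, we obtain the upper bound in (\ref{deteq}).

For the lower bound we estimate (\ref{d1}). If $u\ge n^\sigma$, the integrand is at most $K$ by Theorem \ref{res}(i). It vanishes for $u>\log(1/D_\Lambda)$, unless $D_\Lambda=1$, in which case it vanishes for all $u\ge u_0$. So this range contributes at most $K\log(1/D_\Lambda)$.

If $u_0\le u<n^\sigma$, cut $\Lambda$ into at most $|\Lambda|/m+1$ intervals of length at most $m:=\lfloor u^{1/\sigma}\rfloor$. For large $u_0$, Theorem \ref{res}(i) applies at the scale $m$. It holds for every phase, so it applies to each of these intervals. By (\ref{cut}),
$$\nu(\Lambda,I(E,e^{-u}))\le(K+2)\big(|\Lambda|/m+1\big).$$
Since $1/\sigma>1$, this range contributes at most $C(n\,u_0^{1-1/\sigma}+n^\sigma)$. Together with (\ref{d2}) and (\ref{d3}), this proves the lower bound.

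Finally, let $\Lambda=[a,a']$ and $i\le j$. Cramer's rule gives
$$|G_\Lambda(i,j)|=\frac{|\det(H_{[a,i-1]}-E)|\;|\det(H_{[j+1,a']}-E)|}{|\det(H_\Lambda-E)|}.$$
So (\ref{green}) follows from (\ref{deteq}) with $\eta/3$ in place of $\eta$.
\end{proof}

We will combine (\ref{green}) with the usual boundary formula. If $H\psi=E\psi$ on $\Lambda=[a,a']$ and $D_\Lambda>0$, then
\begin{equation}\label{poisson}
\psi_i=G_\Lambda(i,a)\,\psi_{a-1}+G_\Lambda(i,a')\,\psi_{a'+1}\qquad\text{for }i\in\Lambda .
\end{equation}

\section{Proof of the main results. Final remarks}

\begin{proof}[Proof of the statement {\rm (P)}]
For $|\lambda|<1$ there is nothing to prove, as $L\ge0$. Let $|\lambda|\ge1$, so that $|\varepsilon|\le1$. We may assume $\delta_0<1/e$ in Corollary \ref{ids}. By (\ref{thouless}) and (\ref{idseq}),
\begin{align*}
L(E)-\log|\lambda|&=\int\log|E/\lambda-E'|\,d\tilde N(E')\ \ge\ -\int_0^1\tilde N(I(E/\lambda,\delta))\,\frac{d\delta}\delta\\
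&\ge-\log\frac1{\delta_0}-\int_1^\infty u^{-b}\,du .
\end{align*}
The last expression is finite and does not depend on $\omega$, $\lambda$ or $E$.
\end{proof}

\begin{proof}[Proof of the statement {\rm (C)}]
The moments of $N$ are continuous in $(\omega,\lambda)$, so the measure $N$ is weakly continuous in $(\omega,\lambda)$. It has no atoms, by Corollary \ref{ids} for $\lambda\ne0$ and by direct computation for $\lambda=0$. Hence the IDS is jointly continuous.

By weak continuity, $L(\omega,\lambda,E+i\eta)$ is jointly continuous for each $\eta>0$. By (\ref{lift}) and (\ref{idseq}),
$$0\le L(E+i\eta)-L(E)\le\int_0^{\sqrt\eta}N(I(E,\delta))\,\frac{d\delta}\delta+\frac\eta2\le C\Big(\log\frac1\eta\Big)^{1-b}$$
for small $\eta$. This is uniform in $\omega$, in $E$, and in $\lambda$ in compact subsets of $\R\setminus\{0\}$. So $L$ is jointly continuous where $\lambda\ne0$.

Consider a point with $\lambda=0$. If $|E|>2$, then $E$ is outside the spectrum, and continuity follows from the weak continuity of $N$. If $|E|\le2$, then $L$ vanishes at that point. It is nonnegative, and it is upper semicontinuous, being a decreasing limit of continuous functions. So it is continuous there.

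\smallskip
Now let $\omega$ be Diophantine and $\lambda\neq0$; the case $\lambda=0$ is trivial. Let $I\subset U$ be a compact interval, and let $\gamma>0$ be the minimum of $L$ on a compact neighborhood of $I$ in $U$. For $E\in I$ and small $\delta$, put $n:=\lceil2K\gamma^{-1}\log\frac1\delta\rceil$. Then $2\delta\le e^{-n^\sigma}$. We claim that
\begin{equation}\label{pm}
\mes\big[x:\nu([1,m],I(E,\delta))\ge1\big]\le m\,(2\delta)^{\theta_0}\qquad\text{for all }m\ge1 .
\end{equation}

By Theorem \ref{res}(ii), for $x$ outside a set of this measure we have
$$\dist(E,\spec H_\Lambda(x))\ge2\delta\qquad\text{for all }i\in[1,m]\text{ and all }\Lambda\subset[i-n,i+n].$$
Suppose that for such an $x$ the matrix $H_{[1,m]}(x)$ has an eigenvector $\psi$ with eigenvalue $E'\in I(E,\delta)$. Let $|\psi_i|$ be its largest entry, and set $\psi_0=\psi_{m+1}=0$. Apply (\ref{poisson}) and (\ref{green}) at the energy $E'$, with $\Lambda=[i-n,i+n]\cap[1,m]$ and $\eta=\gamma/4$. Each boundary term either vanishes or comes from an endpoint at distance $n$ from $i$. Therefore
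$$|\psi_i|\le2e^{-3\gamma n/4}\delta^{-K}|\psi_i|\le2e^{-\gamma n/4}|\psi_i|,$$
which is impossible for small $\delta$. This proves (\ref{pm}).

By Lemma \ref{tree},
$$N(I(E,\delta))\le2\sum_{j\ge0}\min\{2^{-j},(2\delta)^{\theta_0}\}\le C\delta^{\theta_0/2}.$$
So $N$ is H\"older continuous on $I$ with exponent $\theta:=\theta_0/2$. By Lemma \ref{NtoL}, so is $L$.
\end{proof}

\begin{proof}[Proof of the statement {\rm (AL)}]
We may assume $\lambda\ne0$. Fix $\kappa,\tau$, and let $(\omega,x)\in DC_{\kappa,\tau}\times\T^d$ satisfy
\begin{equation}\label{nodouble}
(\omega,x)\notin\mathcal D(n,\lambda,e^{-n^\sigma})\qquad\text{for all large }n .
\end{equation}
By Theorem \ref{res}(iii) and the Borel--Cantelli lemma, (\ref{nodouble}) holds for every $\omega\in DC_{\kappa,\tau}$ and almost every $x$. It also holds for every $x$ and almost every $\omega\in DC_{\kappa,\tau}$. Countably many sets $DC_{\kappa,\tau}$ cover almost all of $\Omega$. So (a) and (b) both follow if (\ref{nodouble}) implies localization.

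By Shnol's theorem (see \cite{DF}), for spectrally almost every $E$ the equation $H(x)\psi=E\psi$ has a nonzero polynomially bounded solution. It suffices to prove (\ref{rate}) for every such solution with $L:=L(E)>0$.

Pick $i$ with $\psi_i\ne0$, and apply (\ref{poisson}) and (\ref{green}) in $[-m,m]$. Either $D_{[-m,m]}=0$, or $|\psi_i|\le e^{-Lm+o(m)}D_{[-m,m]}^{-K}$. In both cases,
\begin{equation}\label{center}
\dist\big(E,\spec H_{[-m,m]}(x)\big)\le e^{-Lm/(2K)}\qquad\text{for all large }m .
\end{equation}

Fix a small $\zeta>0$. For large $\ell$, let $m=\lfloor\zeta\ell\rfloor$, $n=2\ell$ and $\Lambda=[m+1,2\ell]$. The right hand side of (\ref{center}) is less than $\frac12e^{-n^\sigma}$. So (\ref{nodouble}) gives $D_\Lambda\ge\frac12e^{-n^\sigma}$. By (\ref{poisson}) and (\ref{green}),
$$|\psi_\ell|\le e^{-L(1-\zeta)\ell+o(\ell)} .$$
The same argument works for $\ell\to-\infty$. As $\zeta$ is arbitrary, the upper limit in (\ref{rate}) is at most $-L$.

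The entries of the transfer matrix between the sites $0$ and $\ell$ are, up to sign, determinants of boxes. By (\ref{deteq}), its norm is at most $e^{L|\ell|+o(|\ell|)}$. It has determinant one, so its inverse has the same norm. Hence the lower limit in (\ref{rate}) is at least $-L$.

\smallskip
It remains to prove (\ref{dl}). Let $\gamma:=\min_IL$. For large $|\ell|$ put
$$n=2|\ell|,\qquad m=\lfloor|\ell|/3\rfloor,\qquad\delta=e^{-\gamma|\ell|/(20K)} .$$
For almost every $x$, the integrand in (\ref{dl}) is at most $\sum_\psi|\psi_0\psi_\ell|$, where $\psi$ runs over an orthonormal set of eigenfunctions with eigenvalues in $I$. By the Cauchy--Schwarz and Bessel inequalities,
\begin{equation}\label{bessel}
\sum_\psi|\psi_i\psi_j|\le1\qquad\text{for all }i,j .
\end{equation}

Let $(\omega,x)\notin\mathcal D(n,\lambda,\delta)$. For each eigenvalue in $I$, one of the disjoint intervals $[-m,m]$ and $[\ell-m,\ell+m]$ has $D_\Lambda\ge\delta/2$. By (\ref{poisson}) and (\ref{green}), with $\eta$ small,
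$$|\psi_0\psi_\ell|\le e^{-\gamma|\ell|/4}\sum_{\pm}\big(|\psi_{\pm(m+1)}\psi_\ell|+|\psi_0\psi_{\ell\pm(m+1)}|\big).$$
By (\ref{bessel}), the integrand is then at most $4e^{-\gamma|\ell|/4}$. The remaining phases have measure at most $\delta^{\theta_0}$, and there the integrand is at most $1$. This proves (\ref{dl}) and completes the proof of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sec}]
By the second part of Corollary \ref{ids}, for fixed $\lambda\ne0$ we have $N(I(E,\delta))\le C\delta^\theta$ for all $\omega$, $E$ and $\delta$. Apply Lemma \ref{NtoL} with $I=\R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (AL), it is enough to show that $U=\R$. In case (i) this is (\ref{pos}), with $\lambda_0=e^{C(v)}$.

In case (ii), consider first $\omega=0$. The transfer matrices are then powers of a single matrix with trace $\lambda v(x)-E$. For every $E$, this trace exceeds $2$ in absolute value on a nonempty open set of phases. So $L(0,\lambda,E)>0$ for all $E$. For large $|E|$ we have $L>0$ for all $\omega$, by (\ref{thouless}). By joint continuity and compactness, $L(\omega,\lambda,E)>0$ for all $E$ and all $\omega$ near $0$.
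\end{proof}

\begin{remark}\label{example}{\rm
The words ``almost every'' cannot be removed from Theorem \ref{main}. For (C), this follows from \cite{XZ}. For (P), there is a simple example. It also shows that the transversality condition in \cite{K1} cannot just be dropped, even when $s<2$ and $\omega$ is a fixed Diophantine frequency.

Let $d=1$ and let $\omega/2\pi$ be irrational. Choose an arc $Y$ such that $Y$, $Y+\omega$ and $Y+2\omega$ are disjoint. Let $f\ne0$ be a Gevrey function of any order $s>1$ supported in $Y$, and put
$$v(x):=f(x)-f(x-2\omega).$$
Along each orbit the potential vanishes, except on disjoint triples of consecutive sites, where its values are $a,0,-a$. Let $A(a)=\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$. Then
$$A(-a)A(0)A(a)=A(0)^3,$$
a cancellation of the kind familiar from random polymer models. So each transfer matrix at $E=0$ is a power of the rotation $A(0)$, up to at most two factors at each end. Hence $L(\omega,\lambda,0)=0$ for \emph{every} $\lambda$, although $v$ is not constant.
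}\end{remark}

\begin{remark}\label{analytic}{\rm
Some of the conclusions are false for analytic functions. Let $v(x)=\cos x$ and $0<|\lambda|\le2$. Then $L(\omega,\lambda,0)=0$ whenever $\omega/2\pi$ is irrational, because $0$ is in the spectrum and $L$ vanishes there \cite{BJ}. At $\omega=\pi$, the two-step transfer matrix has trace $-2-\lambda^2\cos^2x$, so $L(\pi,\lambda,0)>0$. Thus $L$ is discontinuous in $\omega$. By Theorem \ref{main}, almost every Gevrey perturbation, however small, removes all such discontinuities. Similarly, the IDS of the cosine potential can fail to be H\"older continuous at Liouville frequencies \cite{ALSZ}, in contrast with Theorem \ref{sec}.
}\end{remark}

\begin{remark}\label{final}{\rm
Several questions remain open here.

First, our argument says nothing about the spectral type on the set where $L=0$. One would like to know whether, for $d=1$, a prevalent smooth potential has purely absolutely continuous spectrum there, as a prevalent analytic one does.

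Second, we have not looked for the sharp arithmetic condition in (AL). For $d=1$ and a prevalent smooth function, one expects localization wherever $L(E)$ exceeds $\limsup_{k\to\infty}\frac1k\log\frac1{\|k\omega\|}$.

Third, we vary infinitely many Fourier coefficients of $v$. We do not know whether a finite number of them would be enough.
}\end{remark}

\end{document}
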